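\documentclass[11pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Hubs}{\texttt{DiamHubs}}
\newcommand{\Stars}{\texttt{DiamStars}}

\begin{document}
\title{Approximating the Diameter of a Point Set by Covering Its Long Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to $\eps$-approximate the diameter of $n$ points in $\R^d$,
deterministically, in time
$O(\min\{n/\eps^{d/12+\alpha},\ n+n^{2/3}/\eps^{(d-1)/6+\alpha}\})$, for any
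fixed $d$ and $\alpha>0$. The best previous bounds of these two forms were
roughly $n/\eps^{d/4}$ and $n\log(1/\eps)+1/\eps^{(d-1)/2+\alpha}$. The first
bound extends to the bichromatic closest pair. The algorithms cover the almost
diametrical pairs by bicliques, and their analysis rests on an incidence bound
for Macbeath regions. For such covers, the exponent $d/12$ cannot be lowered
below $d/12.5-O(1)$.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in $\R^d$, where $d\ge2$ is a constant. Its
diameter $\Delta$ is the largest distance between two of its points, and an
\emph{$\eps$-approximation} is a pair $p,q\in P$ with $|pq|\ge(1-\eps)\Delta$.
In three dimensions the exact diameter can be found in $O(n\log n)$ expected
time \cite{CS89}. As $d$ grows, the exponent of $n$ in any exact algorithm must
approach $2$, unless the strong exponential time hypothesis fails \cite{SXY26}.

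Approximation avoids this, at the price of a large power of $1/\eps$. Har-Peled
\cite{Har01} gave a simple algorithm that refines pairs of subsets of $P$ and
discards the short ones. It takes $O((n+1/\eps^{3(d-1)/2})\log(1/\eps))$ time.
After improvements by Chan \cite{Cha06} and by Arya and Chan \cite{AC14}, the
best bound known to us is
\begin{equation}\label{eq:old}
   O\bigl(n\log(1/\eps)+1/\eps^{(d-1)/2+\alpha}\bigr),
\end{equation}
due to Arya, da Fonseca and Mount \cite{AFM17}. Here and below, $\alpha>0$ is an
arbitrarily small constant. Chan \cite{Cha17} independently obtained a similar
bound. Combined with the quadratic algorithm, \eqref{eq:old} gives roughly
$n/\eps^{d/4}$ time. The same exponent $d/4$ is the record for the approximate
bichromatic closest pair \cite{AFM17,Cha17}.

Write $N=1/\eps^{(d-1)/2}$. Since \eqref{eq:old} is almost linear for $n\ge N$,
the difficult inputs are those with $n<N$. For them, one had to choose between
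paying $N$ and running an almost quadratic exact algorithm. We do polynomially
better than both. Our running time (Theorem~\ref{thm:main}) is
\[
   O\Bigl(\min\Bigl\{\frac{n}{\eps^{d/12+\alpha}},\quad
   n+\frac{n^{2/3}}{\eps^{(d-1)/6+\alpha}}\Bigr\}\Bigr).
\]
The first bound divides the exponent $d/4$ by three, and it also holds for the
bichromatic closest pair. The second is essentially $n+n^{2/3}N^{1/3}$. It
implies \eqref{eq:old} without the logarithm, and it is polynomially smaller
than \eqref{eq:old} whenever $n$ is polynomially smaller than $N$. For example,
at $n=\sqrt N$ the time drops from $N^{1-O(1/d)}$ to about $N^{2/3}$.

The idea is as follows. As in \cite{Har01}, we repeatedly refine pairs $(A,B)$
of subsets of $P$. However, $A$ and $B$ need not be small. We only ask that all
the distances between them be almost the same. To refine a pair, we group its
points into classes that behave alike, and cover the graph of long pairs of
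classes by bicliques. A Fourier argument shows that this graph is sparse. It
also shows that the graph has large bicliques if its degrees are large. In
either case there is a cover that uses each point few times.

Section~\ref{sec:prelim} sets up notation and reviews earlier techniques.
Section~\ref{sec:alg} describes the algorithms, and Section~\ref{sec:analysis}
analyzes them. Section~\ref{sec:lower} shows that our covers are close to
optimal, and gives evidence that the exponent in \eqref{eq:old} cannot simply be
lowered. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We work in the real RAM with floors and square roots. Scale $P$ so that the
longest side of its bounding box is $1$; then $1\le\Delta\le\sqrt d$. Fix a
large constant $L=L(d,\alpha)$, and a small $\rho$ with $1/\rho$ an integer and
$\rho^L=\Theta(\eps)$. Constant factors may depend on $d$ and $L$. The
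\emph{exponents} hidden in $\poly(1/\rho)$ and $\rho^{-O(\cdot)}$ depend only on
$d$. The notation $\tO$ hides powers of $\log(1/\rho)$. The unit ball is
$\Ball$, and $|X|$ is the volume of a body $X$.

\subsection{Flat pairs and instances}

A pair $(A,B)$ of nonempty point sets is \emph{$\delta$-flat} if the numbers
$|pq|^2$, for $p\in A$ and $q\in B$, lie in an interval of length $\delta$. Let
$\Delta(A,B)$ be the largest such $|pq|$. Fix $p_0\in A$ and $q_0\in B$, and put
$u=p-p_0$, $v=q-q_0$ and $w=p_0-q_0$. Then
\begin{equation}\label{eq:expand}
  |w|^2-|pq|^2=(|w|^2-|pq_0|^2)+(|w|^2-|p_0q|^2)+2\ip uv .
\end{equation}
Thus $\ip uv=O(\delta)$ in a $\delta$-flat pair. We rescale such pairs by the
following standard device; compare \cite{BH01}.

\begin{lemma}\label{lem:basis}
Let $U\subset\R^k$ be finite, let $\gamma>0$, and let
$U'=U\cup\{\gamma e_1,\dots,\gamma e_k\}$. In linear time one can find an
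invertible matrix $T$, with columns in $U'$, such that $|T^{-1}u|=O(1)$ for all
$u\in U'$. In particular $\|T^{-1}\|=O(1/\gamma)$.
\end{lemma}
\begin{proof}
Let the $i$th column be the vector of $U'$ furthest from the span of the earlier
columns, at distance $h_i>0$. In the Gram--Schmidt frame, $T$ is triangular with
diagonal $h_1,\dots,h_k$, and the $i$th coordinate of every vector of $U'$ is at
most $h_i$ in absolute value. Back substitution bounds the entries of $T^{-1}u$
by $2^k$.
\end{proof}

A $k$-dimensional \emph{instance} consists of $\poly(1/\rho)$ red items
$p=(x_p,a_p)$ and blue items $q=(y_q,b_q)$ in $\Ball\times[-1,1]\subset\R^{k+1}$,
such that the \emph{slack}
\[
   S(p,q)=a_p+b_q-\ip{x_p}{y_q}
\]
is always nonnegative. A pair is \emph{tight} if $S(p,q)\le\rho$. We always
discard the items that are in no tight pair. Throughout,
\[
   H=\rho^{-k/2}.
\]
A \emph{block} is a set of red items together with a set of blue items, with all
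slacks between them $O(\rho)$. It is \emph{narrow} if its vectors $x_p$, or its
vectors $y_q$, form a set of diameter $O(\sqrt\rho)$. A family of blocks has
\emph{load} $(r,s)$ if each red item is in at most $r$ of the blocks and each
blue item is in at most $s$.

\subsection{Earlier techniques}

\paragraph{Kernels.}
The convex hull of $P$ is $\eps$-approximated by that of $O(N)$ of its points
\cite{AHV04}. Arya et al.\ \cite{AFM17} compute such a subset by a recursion of
constant depth that rescales each subproblem. We use this scheme too.
Lemma~\ref{lem:envelope} is a variant of their construction.

\paragraph{Macbeath regions.}
Our classes are versions of the regions of Macbeath \cite{Mac52}. Their packing
properties, and the relation between their volumes and those of polar caps, are
known \cite{AFM17,AAFM20}. Lemma~\ref{lem:ell} proves the form that we need.
Those papers count the regions. Our improvement comes from counting the
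\emph{incidences} between primal and dual regions.

\paragraph{Other tools.}
Using Plancherel's theorem to bound incidences is a standard idea from the study
of Radon transforms. Spectral bounds for graphs of almost diametrical pairs were
recently used for an extremal problem \cite{Kor26}. We save one dimension by
neglecting a product of two quadratic terms; a related device appears in
\cite{CMD26}. Lemma~\ref{lem:balance} is an approachability argument in the
sense of Blackwell \cite{Bla56}.

\section{The Algorithms}\label{sec:alg}

There are two algorithms: \Hubs, which uses $k=d$, and \Stars, which uses
$k=d-1$. They rely on two subroutines, which are constructed in
Section~\ref{sec:analysis}.

\begin{lemma}[Covering]\label{lem:cover}
Given an instance and $\lambda\in[0,1]$, one can compute in $\poly(1/\rho)$ time
$\tO(1)$ families of blocks that together contain all tight pairs. Each family
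has a label $(r,s,\nu)$, consisting of powers of two between $1$ and $O(H)$, and
has load $(r,s)$. One can guarantee either of the following.
\begin{enumerate}
\item[(a)] Every family has $r^\lambda s^{1-\lambda}=\tO(H^{1/6})$.
\item[(b)] Every family has $r^\lambda s^{1-\lambda}\le2\sqrt\nu$ and consists
of $O(H/\nu)$ narrow blocks.
\end{enumerate}
\end{lemma}

\begin{lemma}[Pruning]\label{lem:prune}
Let $k=d-1$ and $0\le l\le L$, and let $(A,B)$ be an $O(\rho^l)$-flat pair of
subsets of $P$. In $O(|A|+|B|+\min(|A|,H^{L-l})\poly(1/\rho))$ time one can find
$A'\subseteq A$, of size $O(H^{L-l})$, such that
$\max_{p\in A'}|pq|^2\ge\max_{p\in A}|pq|^2-O(\rho^L)$ for every $q\in B$.
\end{lemma}

Both algorithms build a forest. A node of level $l$ is an $O(\delta)$-flat pair
$(A,B)$, where $\delta=\rho^l$. Nodes of level less than $L$ are refined as
described below. At the end we take one arbitrary pair of points from each node
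of level $L$, and return the longest.

\paragraph{The roots.}
\Hubs{} starts from $(P,P)$ at level $0$. It uses $R_A=R_B=1$ in what follows.

\Stars{} first prunes $(P,P)$ with $l=0$, obtaining a set $K$. It splits $K$ by
a grid of side $\rho$ and picks a representative in each nonempty cell. The
roots are the $\poly(1/\rho)$ pairs of cells whose representatives are at
distance at least $1/2$, and they have level $1$. Whenever \Stars{} creates a
node, it prunes $A$ against $B$, and then $B$ against $A$. Each of its nodes
carries two numbers with
\begin{equation}\label{eq:inv}
  R_A,R_B\le\sqrt\rho,\quad R_AR_B=\sqrt{\rho\delta},\quad
  \operatorname{diam}A=O(R_A),\quad \operatorname{diam}B=O(R_B).
\end{equation}
At the roots, $R_A=R_B=\sqrt\rho$.

\paragraph{Refining a node.}
Let $u,v,w$ be as in \eqref{eq:expand}. In \Hubs, put $\bar u=u$ and $\bar v=v$.
In \Stars, let $\bar u,\bar v$ be their projections to $w^\perp\cong\R^{d-1}$.
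Apply Lemma~\ref{lem:basis} to the vectors $\bar u$, with $\gamma=\delta/R_B$,
and set
\[
  x_p=T^{-1}\bar u,\quad y_q=-\frac2\delta T^{\mathsf T}\bar v,\quad
  a_p=\frac{|w|^2-|pq_0|^2}{\delta},\quad b_q=\frac{|w|^2-|p_0q|^2}{\delta}.
\]
Round all coordinates to multiples of $\rho$, and merge equal items. Subtract
the minimum slack from every $a_p$. Finally, divide $a,b$ by a large constant
$C$, and $x,y$ by $\sqrt C$. We check below that the result is an instance.
Apply Lemma~\ref{lem:cover} to it, using (a) in \Hubs{} and (b) in \Stars. Each
block yields a child, formed by the points whose items are in the block. In
\Stars, the child multiplies $R_A$ by $\sqrt\rho$ if the block is narrow on the
red side, and otherwise multiplies $R_B$ by $\sqrt\rho$.

\paragraph{Choosing $\lambda$.}
The \emph{history} of a node is the sequence of labels $(r_i,s_i,\nu_i)$ of the
families on the path from its root. Let $2^m=O(H)$ bound all labels, and put
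$W=m\sqrt L$ and $Z=\sum_i\log_2(r_i/s_i)$. The node uses the number
$\lambda\in[0,1]$ closest to $1/2+Z/(2W)$. Thus, the side that has been copied
more often so far is charged more for further copies.

\begin{lemma}\label{lem:correct}
Both algorithms are well defined and return a pair with
$|pq|^2\ge\Delta^2-O(\rho^L)$. In \Hubs, every pair with
$|pq|^2\ge\Delta^2-\rho^L$ belongs to a node of level $L$.
\end{lemma}
\begin{proof}
Consider a node. In \Stars{} we have $|w|=\Theta(1)$ and
$2\ip wu+|u|^2=|pq_0|^2-|w|^2=O(\delta)$. Hence $|u-\bar u|=O(R_A^2+\delta)$,
and likewise $|v-\bar v|=O(R_B^2+\delta)$. By \eqref{eq:inv} and
$\delta\le\rho$, their product is $O(\rho\delta)$. So in both algorithms
$\ip{\bar u}{\bar v}=\ip uv+O(\rho\delta)=O(\delta)$.

Every column of $T$ is a vector $\bar u$ or has length $\delta/R_B$. Therefore
$y_q=O(1)$. Also $x_p,a_p,b_q=O(1)$. Thus we get an instance for large $C$, and
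by \eqref{eq:expand} its slacks satisfy
\[
   C\cdot S(p,q)=\frac{\Delta(A,B)^2-|pq|^2}{\delta}+O(\rho),
\]
where the error term does not depend on $C$. It follows that every child is
$O(\rho\delta)$-flat. Moreover, for large $C$, every pair with
$|pq|^2\ge\Delta(A,B)^2-\rho\delta$ is tight, and so passes to a child.

We next verify \eqref{eq:inv} for a child in \Stars. Since $\delta\le R_AR_B$,
we have $\|T\|=O(R_A)$ and $\delta\|T^{-1}\|=O(R_B)$. If the block is narrow on
the red side, its vectors $\bar u$ form a set of diameter $O(\sqrt\rho R_A)$.
Also $|u-\bar u|=O(R_A^2+\delta)=O(\sqrt\rho R_A)$. The blue case is the same,
using $\bar v=-(\delta/2)T^{-\mathsf T}y_q$.

Finally, applying the guarantee of Lemma~\ref{lem:prune} to the two ends of the
diameter in turn shows that $K$ has squared diameter at least
$\Delta^2-O(\rho^L)$. Its longest pair is in a root. Refinement keeps the
longest pair of a node, each pruning loses $O(\rho^L)$, and the nodes of level
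$L$ are $O(\rho^L)$-flat.
\end{proof}

\section{Analysis of \Hubs{} and \Stars}\label{sec:analysis}

The plan is this. We bound incidences between two packings
(Lemma~\ref{lem:fourier}), and attach suitable ellipsoids to the items
(Lemma~\ref{lem:ell}). This shows that the graph of tight pairs is sparse
(Lemma~\ref{lem:classes}) and has a small system of bicliques
(Lemma~\ref{lem:hubs}). The two subroutines and the running time follow from
these facts.

\subsection{Counting tight pairs}

\begin{lemma}\label{lem:fourier}
Let $\{X_i\}$ and $\{Y_j\}$ be two finite families of ellipsoids in $\R^k$, each
pairwise disjoint. Let $f,h$ be measurable functions such that
$\sigma(x,y)=f(x)+h(y)-\ip xy$ is finite and nonnegative on
$\bigcup X_i\times\bigcup Y_j$. For $\tau>0$, let $n_j$ be the number of indices
$i$ with $\sigma\le\tau$ on $X_i\times Y_j$. Then
\[
   \sum_j n_j^2\,|Y_j|=O\Bigl(\tau^k\sum_i\frac1{|X_i|}\Bigr).
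\]
\end{lemma}
\begin{proof}
The $k$th derivative of $e^{-t^2/2}$ has constant sign beyond its largest root.
Translating it and multiplying by a constant, we get a function $\psi$ that is
positive on $[0,\infty)$ and at least $1$ on $[0,1]$. We have
$\psi(t)=\int\hat\psi(\xi)e^{\mathrm i\xi t}d\xi$, where
$|\hat\psi(\xi)|=O(|\xi|^ke^{-\xi^2/2})$.

Let $\varphi=\sum_i\mathbf 1_{X_i}/|X_i|$ and $\chi=\sum_jn_j\mathbf 1_{Y_j}$.
Since $\sigma\ge0$, the negative values of $\psi$ play no role, and
\begin{align*}
 \|\chi\|_2^2&\le\iint\psi\bigl(\sigma(x,y)/\tau\bigr)\varphi(x)\chi(y)\,dx\,dy\\
 &=\int\hat\psi(\xi)\iint
   \bigl(e^{\mathrm i\xi f(x)/\tau}\varphi(x)\bigr)
   \bigl(e^{\mathrm i\xi h(y)/\tau}\chi(y)\bigr)
   e^{-\mathrm i\xi\ip xy/\tau}\,dx\,dy\,d\xi .
\end{align*}
By Plancherel and Cauchy--Schwarz, the inner double integral is at most
$(2\pi\tau/|\xi|)^{k/2}\|\varphi\|_2\|\chi\|_2$ in absolute value. As
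$\int|\hat\psi(\xi)||\xi|^{-k/2}d\xi$ is finite,
$\|\chi\|_2=O(\tau^{k/2}\|\varphi\|_2)$. Squaring gives the claim.
\end{proof}

For a closed convex function $g:\R^k\to\R\cup\{\infty\}$, let
$g^*(y)=\sup_x(\ip xy-g(x))$ be its conjugate. Recall that $g^{**}=g$. Define
\[
   D_g(x,y)=g(x)+g^*(y)-\ip xy+\rho\ \ge\ \rho .
\]
Write $x\approx_g x'$ if $D_g(x,y)$ and $D_g(x',y)$ are within a constant factor
of each other, uniformly over the set $\dom g^*$ on which $g^*$ is finite.

\begin{lemma}\label{lem:ell}
Suppose that $|g|=O(1)$ on $2\Ball$ and that $\dom g^*$ has nonempty interior.
To each $x\in\Ball$ one can assign ellipsoids $M_g(x)$ and $F_g(x)$ such that:
\begin{enumerate}
\item[(i)] $|M_g(x)|\,|F_g(x)|=\Theta(\rho^k)$ and $F_g(x)\subseteq O(1)\Ball$;
\item[(ii)] $x'\approx_g x$ for $x'\in M_g(x)$, and $D_g(x,y)\le2\rho$ for
$y\in F_g(x)$;
\item[(iii)] if $M_g(x)$ meets $M_g(x')$, or $F_g(x)$ meets $F_g(x')$, then
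$x\approx_g x'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the closed convex set $Q=\{y: D_g(x,y)\le2\rho\}$. For $y\in Q$ and a
unit vector $e$ we have $\ip ey\le g(x+e)-g(x)+\rho$, so
$Q\subseteq O(1)\Ball$. Let $y_0$ be a subgradient of $g$ at $x$, so that
$D_g(x,y_0)=\rho$. For $y\in\dom g^*$, write $t=D_g(x,y)$. Convexity gives
$y_0+(\rho/t)(y-y_0)\in Q$. In particular $Q$ has nonempty interior. By John's
theorem, $c+E\subseteq Q\subseteq c+kE$ for a point $c$ and an origin-centered
ellipsoid $E$. Hence
\begin{equation}\label{eq:star}
   y-y_0\in(2kt/\rho)E .
\end{equation}
Set $F_g(x)=c+E/2$ and $M_g(x)=x+(\rho/4k)E^\circ$, where $E^\circ$ is the polar
ellipsoid. This gives (i) and the second half of (ii).

If $x+e\in M_g(x)$, then $|\ip e{y-y_0}|\le t/2$ by \eqref{eq:star}. Therefore
\[
  g(x+e)-g(x)-\ip e{y_0}=\sup_y\bigl(\ip e{y-y_0}-D_g(x,y)+\rho\bigr)
  \in[0,\rho/2].
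\]
Subtracting $\ip e{y-y_0}$ gives $D_g(x+e,y)-t\in[-t/2,t]$. This proves (ii),
and with it the first half of (iii).

Now let $y_1\in F_g(x)\cap F_g(x')$. The function $\ell(y)=D_g(x',y)-D_g(x,y)$
is affine. It is at least $-\rho$ on $Q\supseteq y_1+E/2$, and at most $\rho$ at
$y_1$. So its linear part is at most $4\rho$ in absolute value on $E$. By
\eqref{eq:star}, $y-y_1\in(4kt/\rho)E$. Thus $\ell(y)\le\rho+16kt$, that is,
$D_g(x',y)\le(2+16k)D_g(x,y)$. The reverse bound is symmetric.
\end{proof}

Now fix an instance. For the analysis only, add \emph{dummy} blue items
$(y,2\sqrt k+2)$, for $y\in\{-2,2\}^k$. All their slacks are $\Theta(1)$. Let
$h$ be the lower convex envelope of all blue items, so $\dom h=[-2,2]^k$. That
is, $h(y)=\sum_q\theta_q(y)b_q$ for convex weights with
$\sum_q\theta_q(y)y_q=y$. Let $f(x)=h^*(x)=\max_q(\ip x{y_q}-b_q)$, and write
$D=D_f$. Both $f$ and $h$ are $O(1)$ on $2\Ball$, and $D_h(y,x)=D(x,y)$.

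Let $p$ be a red item, or the midpoint of two red items, and suppose that it has
slack $O(\rho)$ with some blue item. In the identity
\[
  S(p,q)+\rho=D(x_p,y_q)+(a_p-f(x_p))+(b_q-h(y_q))
\]
all three terms are nonnegative. So the second term is $O(\rho)$. The third is
at most $\rho$ for every non-dummy $q$, since $q$ is in a tight pair.
Consequently, for non-dummy $q$ and for $y\in\dom h$,
\begin{equation}\label{eq:SD}
  S(p,q)+\rho=\Theta(D(x_p,y_q)),\qquad
  \sum_{q'}\theta_{q'}(y)\,(S(p,q')+\rho)=\Theta(D(x_p,y)).
\end{equation}
The sum includes the dummies, and equals $a_p+h(y)-\ip{x_p}y+\rho$.

Call two such red points $p,p'$ \emph{$c$-similar} if $S(p,q)+\rho$ and
$S(p',q)+\rho$ are within a factor $c$ for every non-dummy $q$. Similarity of
blue items is defined symmetrically.

\begin{lemma}\label{lem:classes}
In $\poly(1/\rho)$ time, one can partition the items of each color into
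\emph{classes} with the following properties. Any two items of a class are
$O(1)$-similar, and their vectors are at distance $O(\sqrt\rho)$. The graph $G$
that joins two classes when they span a tight pair has $O(H)$ edges.
\end{lemma}
\begin{proof}
Let $c_1$ be a large constant. Scan the red items. An item $p$ joins the class
of an existing representative $p'$ if they are $c_1$-similar and
$|x_p-x_{p'}|\le c_1\sqrt\rho$. If there is no such $p'$, then $p$ becomes a
representative. Treat the blue items likewise. It remains to count the edges.

Let $\tilde f(x)=f(x)+|x|^2/2$. We claim that
\begin{equation}\label{eq:harnack}
  x\approx_{\tilde f}x'\quad\Longrightarrow\quad
  D(x',y)+|x-x'|^2/2=O(D(x,y))\quad\text{for all }y\in\dom h .
\end{equation}
Indeed, $\Gamma(z)=D(z,y)+|z-x|^2/2$ differs from $\tilde f(z)-\ip z{x+y}$ by a
constant. So $D_{\tilde f}(z,x+y)=\Gamma(z)-\kappa$, where
$\kappa=\inf\Gamma-\rho\ge0$. If $\Gamma(x')-\kappa\le c(\Gamma(x)-\kappa)$ with
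$c\ge1$, then $\Gamma(x')\le c\,\Gamma(x)=cD(x,y)$, as claimed. The same
argument applies to $\tilde h(y)=h(y)+|y|^2/2$, with the variables exchanged.

For a red class $i$ with representative $p_i$, let $X_i=M_{\tilde f}(x_{p_i})$.
For a blue class $j$ with representative $q_j$, let
$Y_j=M_{\tilde h}(y_{q_j})$. By \eqref{eq:SD} and \eqref{eq:harnack}, if
$x_p\approx_{\tilde f}x_{p'}$ then $p,p'$ are $O(1)$-similar. Taking a tight
partner of $p$ shows also that $|x_p-x_{p'}|=O(\sqrt\rho)$. So, for large $c_1$,
Lemma~\ref{lem:ell}(iii) implies that the $X_i$ are pairwise disjoint, and that
so are the ellipsoids $F_{\tilde f}(x_{p_i})$. The same holds for the blue
classes. By Lemma~\ref{lem:ell}(i),
\begin{equation}\label{eq:pack}
   \sum_i1/|X_i|=O(\rho^{-k}),\qquad \sum_j1/|Y_j|=O(\rho^{-k}).
\end{equation}
If $ij$ is an edge, then $S(p_i,q_j)=O(\rho)$. By \eqref{eq:harnack} and its
blue version, $D=O(\rho)$ on $X_i\times Y_j$. Lemma~\ref{lem:fourier} now gives
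$\sum_j\deg(j)^2|Y_j|=O(1)$. Hence
\[
  \sum_j\deg(j)\le\Bigl(\sum_j\deg(j)^2|Y_j|\Bigr)^{1/2}
  \Bigl(\sum_j1/|Y_j|\Bigr)^{1/2}=O(\rho^{-k/2}).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hubs}
In $\poly(1/\rho)$ time one can compute blocks, called \emph{hubs}, each formed
by a set $I_z$ of red classes and a set $J_z$ of blue classes, such that
$\sum_z|I_z||J_z|=O(H)$ and the following holds. For any red classes $i,i'$,
possibly equal, that have a common neighbor in $G$, some hub $z(i,i')$ contains
$i$, $i'$ and all their common neighbors. The same is true with the colors
exchanged.
\end{lemma}
\begin{proof}
For each such $i,i'$, form the midpoint of $p_i$ and $p_{i'}$. It has slack
$O(\rho)$ with every item in a common neighbor. Cluster the midpoints greedily
as before, using only $c_2$-similarity, for a large constant $c_2$. Consider a
cluster with representative $z=(x_z,a_z)$. For each of its midpoints, put the
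two classes $i,i'$ in $I_z$ and all their common neighbors in $J_z$.

Slacks are nonnegative, and the slack of a midpoint is the average of the slacks
of its ends. Hence
\begin{equation}\label{eq:dom}
  S(p_i,q)=O(S(z,q)+\rho)\ \text{ for } i\in I_z\text{ and all }q,
  \qquad S(z,q_j)=O(\rho)\ \text{ for } j\in J_z .
\end{equation}
The first bound holds trivially for the dummies. By \eqref{eq:dom}, $(I_z,J_z)$
is a block.

Put $M_z=M_f(x_z)$ and $F_z=F_f(x_z)$. For large $c_2$, \eqref{eq:SD} and
Lemma~\ref{lem:ell}(iii) show that the $M_z$ are pairwise disjoint, and that so
are the $F_z$. Let $i\in I_z$. By \eqref{eq:dom} and the second part of
\eqref{eq:SD}, $D(x_{p_i},y)=O(D(x_z,y))$ for all $y\in\dom h$. With
\eqref{eq:harnack}, this gives $D=O(\rho)$ on $X_i\times F_z$. For $j\in J_z$ we
have $D(x_z,y_{q_j})=O(\rho)$, and therefore $D=O(\rho)$ on $M_z\times Y_j$. Two
applications of Lemma~\ref{lem:fourier}, together with \eqref{eq:pack}, give
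\[
   \sum_z|I_z|^2|F_z|=O(1),\qquad\sum_z|J_z|^2|M_z|=O(1).
\]
Since $|M_z||F_z|=\Theta(\rho^k)$, Cauchy--Schwarz yields
$\rho^{k/2}\sum_z|I_z||J_z|=O(1)$. The construction of the classes is symmetric
in the colors, so the whole argument can be repeated with the colors exchanged.
\end{proof}

\subsection{Covering}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
It suffices to cover the edges of $G$ by blocks made of whole classes.

\emph{Part (b).} For powers of two $\beta_1,\beta_2$, consider the edges whose
red end has degree in $[\beta_1,2\beta_1)$ and whose blue end has degree in
$[\beta_2,2\beta_2)$. There are $\Lambda=\tO(1)$ such groups. The stars of a
group centered at its red vertices are narrow blocks. There are $O(H/\beta_1)$
of them, and we label this family $(1,2\beta_2,\beta_1)$. The stars centered at
the blue vertices get the label $(2\beta_1,1,\beta_2)$. If
$\beta_2^{1-\lambda}\le\sqrt{\beta_1}$, use the red stars. Otherwise
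$\beta_1^\lambda\le\beta_2^{2\lambda(1-\lambda)}\le\sqrt{\beta_2}$, and we use
the blue stars.

\emph{Part (a).} We work in rounds. Suppose that $e$ edges are still uncovered.
Group them as above, by the degrees in the uncovered graph, and let $G'$ be the
largest group. It has at least $e/\Lambda$ edges, at most $e/\beta_1$ red
vertices, and at most $e/\beta_2$ blue vertices. Its two families of stars have
loads $(1,2\beta_2)$ and $(2\beta_1,1)$. We construct two more candidates.

Let $\mu(ij)$ be the number of hubs containing the edge $ij$. Call an edge of
$G'$ \emph{light} if $\mu$ on it is at most twice its average over $G'$. At
least half of the edges of $G'$ are light, and by Lemma~\ref{lem:hubs} they have
$\mu=\tO(H/e)$. Let $J$ be the set of blue vertices with at least
$\beta_2/(4\Lambda)$ light edges. The other blue vertices have at most
$e/(4\Lambda)$ light edges in total. So at least $e/(4\Lambda)$ edges of $G'$
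meet $J$.

Every $j\in J$ is joined by light edges to at least a
$\beta_1\beta_2/(4\Lambda e)$ fraction of the red vertices of $G'$. The greedy
hitting set algorithm therefore finds a set $I$ of $\tO(e/(\beta_1\beta_2))$ red
vertices such that every $j\in J$ has a light edge to some $\pi(j)\in I$. Give
each edge $ij$ of $G'$ with $j\in J$ the key
\[
   \bigl(\pi(j),\,z(i,\pi(j))\bigr).
\]
The hub in this key contains both edges $ij$ and $\pi(j)j$. So the ends of the
edges with a common key form a block. A red vertex $i$ occurs with at most $|I|$
keys, since $i$ and $\pi(j)$ determine the key. A blue vertex $j$ occurs with at
most $\mu(\pi(j)j)$ keys. This family has load $(U,V)$, where
\[
   U=\tO\bigl(e/(\beta_1\beta_2)\bigr),\qquad V=\tO(H/e).
\]
Exchanging the colors gives a fourth candidate, with load $(V,U)$.

Label each candidate by its actual loads, rounded up to powers of two, and by
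$\nu=1$. Keep the one that minimizes $r^\lambda s^{1-\lambda}$. Write
$\beta=\beta_1\beta_2$. For the better family of stars, this quantity is at most
\[
  2\min(\beta_2^{1-\lambda},\beta_1^{\lambda})
  \le2(\beta_2^{1-\lambda})^{\lambda}(\beta_1^{\lambda})^{1-\lambda}
  \le2\beta^{1/4}.
\]
For the better of the other two candidates it is
$O(\sqrt{UV})=\tO(\sqrt{H/\beta})$. Finally,
$\min(\beta^{1/4},\sqrt{H/\beta})\le H^{1/6}$. Each round covers a
$1/(4\Lambda)$ fraction of the remaining edges, so there are $\tO(1)$ rounds.
\end{proof}

\subsection{Pruning}

\begin{lemma}\label{lem:envelope}
Let $0\le l\le L$. Given $n$ affine functions that are $O(1)$ on $[-1,1]^k$, one
can select $O(H^l)$ of them whose maximum is within $O(\rho^l)$ of the maximum
of all of them, everywhere on this cube. This takes
$O(n+\min(n,H^l)\poly(1/\rho))$ time.
\end{lemma}
\begin{proof}
For $l=0$, select any function. For $l>0$, write the functions as
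$\ell_p(y)=\ip{x_p}y-a_p$. Round their coefficients to multiples of $\rho$ to
get red items. The blue items are the points of $\rho\mathbb Z^k$ in the cube,
each with the maximum of the rounded functions as its value $b$. Scaling down by
a large constant gives an instance. In it, a function that is maximal at $y$ is
tight with the grid point nearest to $y$.

By Lemma~\ref{lem:classes} there are $O(H)$ red classes. For each, fix a member
$\ell_0$, with gradient $x_0$, and a grid point $y_0$ tight with it. By
similarity, all differences $\ell_p-\ell_0$ within the class are $O(\rho)$ at
$y_0$, and also at every $y$ where a member of the class is maximal. For such
$y$, therefore, $\ip{x_p-x_0}{y-y_0}=O(\rho)$. Apply Lemma~\ref{lem:basis} to the
vectors $x_p-x_0$, with $\gamma=\rho$. Then all these $y$ lie in the
parallelepiped $y_0+C\rho\,T^{-\mathsf T}[-1,1]^k$, for a constant $C$. On it,
the functions $(\ell_p-\ell_0)/\rho$ are $O(1)$. Recurse on these functions with
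$l-1$, and return the union of the selections over all classes.

Size and error follow by induction. The subproblems at each depth are disjoint,
and there are $O(\min(n,H^l))$ of them. Each takes $\poly(1/\rho)$ time, plus
constant time per function, as the rounded coefficients can index a table.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prune}]
Let $\delta=\rho^l$. Apply Lemma~\ref{lem:basis} in $\R^d$ to $B-q_0$, with
$\gamma=\delta$. This gives a parallelepiped $\Pi=q_0+T[-C,C]^d$ containing $B$.
For $p\in A$, the function $z\mapsto(|pz|^2-|p_0z|^2)/\delta$ is affine. By
\eqref{eq:expand} it is $O(1)$ on $\Pi$. Apply Lemma~\ref{lem:envelope}, with
parameter $L-l$, on each of the $2d$ facets of $\Pi$. Let $A'$ be the union of
the selections. It satisfies the required inequality at all points of
$\partial\Pi$.

Now take $q\in B$, and let $p$ be its furthest point in $A$. If $p=q$ there is
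nothing to prove. Otherwise, choose $t\ge0$ with $z=q+t(q-p)\in\partial\Pi$, and
let $p'$ be the point of $A'$ furthest from $z$. Then
\[
  |pq|^2-|p'q|^2\le(1+t)(|pq|^2-|p'q|^2)+t|pp'|^2=|pz|^2-|p'z|^2\le O(\rho^L).
  \qedhere
\]
\end{proof}

\subsection{The running time}

\begin{lemma}\label{lem:balance}
Every history satisfies
$\max(\prod_ir_i,\prod_is_i)\le\rho^{-O(\sqrt L)}\prod_ir_i^{\lambda_i}s_i^{1-\lambda_i}$,
where $\lambda_i$ is the parameter used in its $i$th step.
\end{lemma}
\begin{proof}
Let $\Phi(Z)=Z^2/(2W)$ for $|Z|\le W$, and $\Phi(Z)=|Z|-W/2$ otherwise. Then
$\Phi'$ is $(1/W)$-Lipschitz, and our rule says that $2\lambda-1=\Phi'(Z)$. Each
of the at most $L$ steps changes $Z$ by at most $m$. So at the end
\[
  |Z|\le\Phi(Z)+\frac W2\le\sum_i(2\lambda_i-1)\log_2\frac{r_i}{s_i}
  +\frac{Lm^2}{2W}+\frac W2 .
\]
The last two terms sum to $m\sqrt L$. Add $\sum_i\log_2(r_is_i)$ to both sides,
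divide by two, and exponentiate.
\end{proof}

\begin{theorem}\label{thm:main}
Fix $d\ge2$ and $\alpha>0$. The algorithms \Hubs{} and \Stars{}
deterministically $\eps$-approximate the diameter of $n$ points in $\R^d$ in time
\[
   O\Bigl(\frac n{\eps^{d/12+\alpha}}\Bigr)\qquad\text{and}\qquad
   O\Bigl(n+\frac{n^{2/3}}{\eps^{(d-1)/6+\alpha}}\Bigr),
\]
respectively.
\end{theorem}
\begin{proof}
Correctness is Lemma~\ref{lem:correct}, with $\rho^L$ a small constant times
$\eps$. Let the \emph{size} of a node be $|A|+|B|$, measured after pruning.
Refining a node, including creating and pruning its children, takes
$\poly(1/\rho)$ time per unit of size. There are $\tO(1)$ possible histories, so
it suffices to bound the total size of the nodes with one fixed history.

There are at most $\poly(1/\rho)$ roots, and every node has $\tO(1)$ families.
So a point occurs in at most $\poly(1/\rho)\max(\prod r_i,\prod s_i)$ of these
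nodes.

For \Hubs, Lemmas~\ref{lem:cover}(a) and~\ref{lem:balance} now bound the total
size by
\[
   n\,H^{L/6}\rho^{-O(\sqrt L)}=O\bigl(n\,\eps^{-d/12-O(1/\sqrt L)}\bigr).
\]

For \Stars, we have $H^L=\Theta(N)$. Let $\nu=\prod\nu_i$. By
Lemmas~\ref{lem:cover}(b) and~\ref{lem:balance}, the total size is at most
$n\sqrt\nu\,\rho^{-O(\sqrt L)}$. On the other hand, if the nodes have level $l$,
there are at most $\poly(1/\rho)H^l/\nu$ of them, and each has size
$O(H^{L-l})$. Up to a factor $\rho^{-O(\sqrt L)}$, the total size is thus at
most
\[
   \min\bigl(n\sqrt\nu,\ N/\nu\bigr)\le(n\sqrt\nu)^{2/3}(N/\nu)^{1/3}
   =n^{2/3}N^{1/3}.
\]
Computing $K$ and the roots takes $O(n+\min(n,N)\poly(1/\rho))$ time, and
$\min(n,N)\le n^{2/3}N^{1/3}$. Taking $L$ large makes
$\rho^{-O(\sqrt L)}=O(\eps^{-\alpha})$.
\end{proof}

\begin{corollary}
Given $n$ red and blue points in $\R^d$, a $(1+\eps)$-approximate closest
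red--blue pair can be found in $O(n/\eps^{d/12+\alpha})$ expected time.
\end{corollary}
\begin{proof}
A constant factor approximation of the optimal distance can be found in $O(n)$
expected time \cite{KM95}. If it is nonzero, scale it to $1$ and hash the points
into a unit grid. The closest pair lies in two cells at distance $O(1)$. Each
such pair of cells is $O(1)$-flat, and each point is in $O(1)$ of them. Run
\Hubs{} from each of these roots, with $a_p$, $b_q$ and $y_q$ negated, so that
the slack measures the excess over the shortest pair. The analysis is unchanged.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{Covers of the long pairs}

An \emph{$(\eps,c)$-cover} of $P$ is a family of pairs $(A,B)$ of subsets of $P$
with two properties. Every pair of points of length at least $(1-\eps)\Delta$
lies in some $A\times B$, and every pair in every $A\times B$ has length at
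least $(1-c\eps)\Delta$. Its \emph{weight} is $\sum(|A|+|B|)$.

\begin{theorem}\label{thm:cover}
Every set of $n$ points in $\R^d$ has an $(\eps,O(1))$-cover of weight
$O(n/\eps^{d/12+\alpha})$. Conversely, let $d\ge27$ and let $c$ be a constant.
For arbitrarily small $\eps$, there is a set of $n$ points in $\R^d$ for which
every $(\eps,c)$-cover has weight $\Omega(n/\eps^{2\lfloor(d-2)/25\rfloor})$.
\end{theorem}
\begin{proof}
For the upper bound, run \Hubs{} with $\rho^L=\Theta(\eps)$ and
$\rho^L\ge2d\eps$. Keep the nodes of level $L$ whose lengths are
$(1-O(\eps))\Delta$. The claim follows from Lemma~\ref{lem:correct} and the
proof of Theorem~\ref{thm:main}.

For the lower bound, let $m=\lfloor(d-2)/25\rfloor$. Octonion multiplication is
a bilinear product on $\R^8$ with $|xy|=|x||y|$. Let $1/\sigma$ be a large
integer, and let $\mathcal G_t=(\sigma\mathbb Z^8\cap[-t,t]^8)^m$. Take a red
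element $(x,z)$ and a blue element $(y,w)$ for each member of
$\mathcal G_1\times\mathcal G_9$. Thus $n=\Theta(\sigma^{-16m})$. Define
\[
   S=\sum_{i=1}^m|x_iy_i+z_i+w_i|^2 .
\]
The mixed terms of one summand are $|x_i|^2|y_i|^2$, $2\ip{z_i}{w_i}$,
$2\ip{x_iy_i}{z_i}$ and $2\ip{x_iy_i}{w_i}$. As functions of a red and a blue
element, they have ranks at most $1,8,8,8$. Hence $S=a+b-\ip\xi\eta$, where
$(\xi,a)$ depends only on the red element, $(\eta,b)$ depends only on the blue
one, and $\xi,\eta\in\R^{25m}$ are bounded and determine the elements. For a
small constant $\tau$, map the elements to the unit vectors in the directions
$(1,\tau^2a,\tau\xi)$ and $(\tau^2b,1,-\tau\eta)$. Points of the same color are
then at distance at most $1$. A red and a blue point are at squared distance
$2-\Theta(S)$, and $\Delta^2=2$.

For all $x,y,z\in\mathcal G_1$, some $w\in\mathcal G_9$ gives $S\le2m\sigma^2$.
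So, for a suitable $\eps=\Theta(\sigma^2)$, there are $\Omega(\sigma^{-24m})$
pairs to cover.

In a pair $(A,B)$ of the cover, one side is red, the other is blue, and
$S=O(\sigma^2)$ throughout. Take two elements from each side. The alternating
sum of the four vectors $x_iy_i+z_i+w_i$ shows that
$|x_i-x_i'||y_i-y_i'|=O(\sigma)$. If the values of $x_i$ and $y_i$ in this pair
have diameters $D_1$ and $D_2$, then $(x_i,y_i)$ takes
$O((1+D_1/\sigma)^8(1+D_2/\sigma)^8)=O(\sigma^{-8})$ values. Given $x$ and $y$,
the pair has only $O(1)$ choices for $z$ and for $w$. Therefore
$|A||B|=O(\sigma^{-8m})$, and
\[
   |A|+|B|\ge\sqrt{|A||B|}=\Omega(\sigma^{4m}|A||B|).
\]
Summing over the cover, the weight is
$\Omega(\sigma^{-20m})=\Omega(n/\eps^{2m})$.
\end{proof}

\subsection{The additive exponent}

Can one simply lower the exponent $(d-1)/2$ in \eqref{eq:old}? Doing so would
have a strong consequence for Hopcroft's problem, which asks whether one of $m$
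points in the plane lies on one of $m$ lines. The best general bound for it is
$O(m^{4/3})$ \cite{CZ22}. The lifting below is Erickson's \cite{Eri96}.

\begin{theorem}
Let $d\ge5$ and $\gamma>0$. Suppose that the diameter in $\R^d$ can be
$\eps$-approximated in $O(n^{1+o(1)}+1/\eps^{(d-1)/2-\gamma})$ time. Then for
every $c$ there is a $\kappa$ with the following property. Given $m^\kappa$
instances of Hopcroft's problem, whose coordinates, slopes and intercepts are
integers of absolute value at most $m^c$, one can decide in $m^{\kappa+1+o(1)}$
time whether any of them has an incidence.
\end{theorem}
\begin{proof}
Write an incidence as $xy+z+w=0$, where $(x,z)$ is the point and $(y,w)$ is the
line. Divide $x,y$ by $m^c$ and $z,w$ by $m^{2c}$. Then $S=(xy+z+w)^2$ is either
zero or at least $\sigma=m^{-4c}$. As above, $S=a+b-\ip\xi\eta$, now with
$\xi,\eta\in\R^4$.

Take $t=\Theta(m^{-\kappa/(d-1)})$, and assign unit vectors $e$ to the instances
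so that their lines make angles of at least $Ct$, for a large constant $C$. For
each instance, embed $\R^4$ in $e^\perp$, and map its points and lines to
\[
  t\xi+\bigl(\tfrac12-t^2(a+|\xi|^2/2)\bigr)e
  \qquad\text{and}\qquad
  -t\eta-\bigl(\tfrac12-t^2(b+|\eta|^2/2)\bigr)e .
\]
A point and a line of one instance are at squared distance $1-2t^2S+O(t^4)$. All
images have norm $1/2+O(t^2)$ and lie within $O(t)$ of their $\pm e/2$. So for
large $C$ all other squared distances are at most $1-2t^2$. For large $\kappa$
we have $t^2=o(\sigma)$, and an $\eps$-approximation with $\eps=t^2\sigma/4$
decides the question. Here $n=2m^{\kappa+1}$, and for large $\kappa$ also
$1/\eps^{(d-1)/2-\gamma}=O(t^{-(d-1)})=O(m^\kappa)$.
\end{proof}

\section{Conclusions}\label{sec:concl}

The cost of approximating the diameter can be far below the size
$1/\eps^{(d-1)/2}$ of a kernel. For covers of the long pairs, the best possible
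exponent of $1/\eps$ lies between $2d/25-O(1)$ and $d/12$.

We do not close this gap. Also, Theorem~\ref{thm:cover} bounds only covers; it
does not apply to algorithms that prune points or use algebraic techniques. We
do not know whether $\alpha$ can be removed, which would in particular give
$O(n+1/\eps^{(d-1)/2})$ time. Finally, unlike the algorithm of \cite{Har01},
ours have very large constants and have not been implemented. A practical
version would be of interest.

\end{document}
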